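\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\E{\mathbb E}
\newcommand\Pol{\mathcal P}
\newcommand\eps{\varepsilon}
\newcommand\ind{\mathbf 1}
\newcommand\tri[1]{|\!|\!|#1|\!|\!|}
\newcommand\qed{\hfill$\square$}
\DeclareMathOperator*{\LIM}{LIM}

\title{\bf Factorization of the identity on Hardy-Orlicz spaces,\\ and the primarity of the disk algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} \emph{We prove that the disk algebra is primary, as conjectured by Casazza. So are the polydisk algebras and $L^1/H^1_0$. For every operator $T$ on one of these spaces, or on any Hardy-Orlicz space $HM^\Psi$, the identity factors through $T$ or through $I-T$.}

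\section{Introduction and notation}

\subsection{Introduction}

The Hardy-Orlicz spaces $HM^\Psi$ form a scale which runs from $H^1$ down to the disk algebra $A$. Lef\`evre, Li, Queff\'elec and Rodr\'{\i}guez-Piazza \cite{LLQR} asked how much of a Hardy-Orlicz space is preserved by one particular operator, its injection into the Bergman-Orlicz space. They found that it fixes either a copy of $\ell_\infty$ or no infinite-dimensional subspace at all. We ask how much is preserved by an arbitrary operator from such a space into itself.

For projections this is a classical question. A Banach space $X$ is \emph{primary} if, in every decomposition $X=E\oplus F$, one of the summands is isomorphic to $X$. Casazza \cite{Casazza} conjectured that $H^\infty$ and $A$ are primary. Bourgain \cite{Bprim} settled the case of $H^\infty$ in 1983, in any number of variables. To our knowledge, the case of $A$ has remained open.

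In Section~\ref{fact} we show that, for every operator $T$ on $A$, or on $HM^\Psi$ with no condition on $\Psi$, the identity factors through $T$ or through $I-T$. Section~\ref{other} gives the same result for the polydisk algebras $A(\D^d)$ and for the preduals of the spaces $H^\infty(\D^d)$. In Section~\ref{prim} we deduce the main theorem: \emph{the disk algebra, the polydisk algebras, $L^1/H^1_0$ and the preduals of the spaces $H^\infty(\D^d)$ are primary}.

Primarity was proved for $C[0,1]$ by Lindenstrauss and Pe\l czy\'nski \cite{LP}, for $L^p$ by Enflo and Maurey \cite{Maurey} (see also \cite{AEO}), and for $H^1$ by M\"uller \cite{Muller}. The reflexive Hardy-Orlicz spaces are covered by \cite{LT}, vol.~II, Theorem~2.d.11. Lechner and Speckhofer \cite{LS} obtained the factorization of the identity in a large class of spaces built on the Haar system. These methods do not apply to $A$, which is isomorphic to no Banach lattice and has no such dyadic model. Bourgain's method uses the fact that $H^\infty$ is an $\ell_\infty$-sum of finite-dimensional spaces. It does not apply either: $A$ has a non-separable dual, so it is not a $c_0$-sum of finite-dimensional spaces.

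Our proof borrows three ideas. The representation of analytic functions by martingales with analytic increments goes back to Varopoulos \cite{Varopoulos}. The transfer of such martingales to the circle through lacunary frequencies was used by Bourgain \cite{Bemb}. The removal of off-diagonal terms by random signs was used for the Haar system by Lechner \cite{Lechner}. The work here is to carry out infinitely many steps while keeping analyticity, continuity and a bound for the uniform norm.

\subsection{Notation}

We write $\D$ for the unit disk, $\T$ for the circle, $m$ for the Haar probability measure of $\T$ or $\T^d$, and $\langle f,g\rangle=\int f\bar g\,dm$. We set $e_k(z)=z^k$. The space of trigonometric polynomials is $\Pol$, the span of the $e_k$ with $k\ge1$ is $\Pol_+$, and $A_0=zA$. The Poisson kernel is $P_r$.

An Orlicz function is a convex non-decreasing map $\Psi\colon[0,\infty)\to[0,\infty)$ with $\Psi(0)=0$ and $\Psi(\infty)=\infty$. We give $L^\Psi(\T)$ the Luxemburg norm. The closure of the analytic polynomials in it is $HM^\Psi$; it is the whole of $H^\Psi$ when $\Psi\in\Delta_2$. The identity of a Banach space \emph{factors through} $T$ if $I=QTJ$ for some bounded operators $Q$ and $J$.
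\medskip

For an operator $R$ between the $L^1$ spaces of two probability measures, we put
\[
\tri R=\max\big(\|R\|_{L^1\to L^1},\,\|R\|_{L^\infty\to L^\infty}\big).
\]
On a torus it suffices to define $R$, and to check both bounds, on continuous functions. With adjoints taken for $\langle\cdot,\cdot\rangle$, one has $\tri{R^*}=\tri R$ and $\tri{R_1\otimes R_2}\le\tri{R_1}\,\tri{R_2}$. By interpolation (\cite{BS}, Chapter~3, Theorem~2.2),
\begin{equation}\label{interp}
\|R\|_{L^\Psi\to L^\Psi}\le\tri R .
\end{equation}
A \emph{form} is linear in its first argument and antilinear in the second. For a form $\Theta$ on $A_0\times C(\T)$, we denote by $\tri\Theta$ the infimum of $\tri R$ over the operators $R$ such that $\Theta(f,g)=\langle Rf,g\rangle$ on $A_0\times C(\T)$.
\medskip

We fix a free ultrafilter $\mathcal U$ on the positive integers. For a bounded sequence $\varphi$, defined for $n\ge n_0$, we set
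\[
\LIM_n\varphi(n)=\lim_{N,\,\mathcal U}\frac1{\log N}\sum_{n_0\le n\le N}\frac{\varphi(n)}n\,\cdot
\]
This mean does not depend on $n_0$ and is translation invariant. If $\rho_1,\dots,\rho_k$ is a complete system of residues modulo $k$, then
\begin{equation}\label{dilation}
\LIM_n\frac1k\sum_{i=1}^k\varphi(kn+\rho_i)=\LIM_n\varphi(n),
\end{equation}
because the two defining sums differ by $O(1)$. Finally, on any finite set of sequences, $\LIM$ is approximated as closely as we wish by the average for a finitely supported probability, whose support can be taken beyond any given integer.

\section{Factorization of the identity}\label{fact}

\begin{theorem}\label{main}
Let $X$ be the disk algebra or a space $HM^\Psi$. Let $T$ be a bounded operator on $X$, and let $c=\LIM_n\langle Te_n,e_n\rangle$. For every $\eps>0$, there are operators $J$ and $Q$ on $X$, of norm at most $1+\eps$, such that
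\[
\|QTJ-cI\|\le\eps .
\]
Consequently, the identity of $X$ factors through $T$ or through $I-T$.
\end{theorem}

\noindent{\bf Remarks.} 1) The constant attached to $I-T$ is $1-c$. One of $c$ and $1-c$ has modulus at least $1/2$, so the last assertion follows from the first one by a Neumann series.

2) Multiplication by $z$ is an isometry from $X$ onto the closure $X_0$ of $\Pol_+$, and it does not change $c$. We shall therefore work on $X_0$.

3) We shall obtain $Jf$ as a limit of functions of two variables $(z,w)$, which are polynomials in $z$. The variable $w$ carries the part of $f$ that has not yet been placed on the circle. Lemma~\ref{split} detaches from $w$ a piece which is nearly finite-dimensional. Lemma~\ref{place} puts this piece at high frequencies in $z$, where $T$ acts like a multiplication operator.
\medskip

Say that a form $B$ on $\Pol_+\times\Pol$ is \emph{tame} if there is a constant $C$ such that, for $0<\delta\le1$,
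\begin{equation}\label{tame}
|B(f,g)|\le C\delta\quad\text{whenever}\quad\|f\|_\infty,\|g\|_\infty\le1\ \text{ and }\ \|f\|_1,\|g\|_1\le\delta .
\end{equation}

\begin{lemma}\label{symbol}
{\rm (a)} If $T$ is bounded on $X_0$, the form $\langle Tf,g\rangle$ is tame.

{\rm (b)} For every tame form $B$ there is $a\in L^\infty(\T)$, called its \emph{symbol}, such that
\[
\LIM_nB(z^nf,z^ng)=\int af\bar g\,dm\qquad(f,g\in\Pol).
\]
\end{lemma}

\noindent{\bf Proof.} (a) This is clear for the disk algebra. For $HM^\Psi$, take $f$ and $g$ as in \eqref{tame}. Convexity gives $\|f\|_\Psi\le1/\Psi^{-1}(1/\delta)$. Jensen's inequality for the measure $|g|\,dm/\delta$, of mass at most $1$, gives $|\langle h,g\rangle|\le\delta\,\Psi^{-1}(1/\delta)\,\|h\|_\Psi$. Take $h=Tf$.

(b) By translation invariance, the left-hand side equals $\tau(f\bar g)$ for a linear functional $\tau$ on $\Pol$. Taking $g=1$ and $\delta=1$, we see that $\tau$ is a measure. By means of the Fej\'er kernel, the bound \eqref{tame} for $\tau(f\bar g)$ extends to continuous $f$ and $g$. Let $O\subseteq\T$ be open, and let $f$ be continuous, with compact support in $O$ and $|f|\le1$. Choose a continuous $g$ with $0\le g\le\ind_O$ and $g=1$ on the support of $f$. We get $|\tau(f)|\le C\,m(O)$. Hence $|\tau|\le Cm$. \qed
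\medskip

For an integer $M\ge1$, let $\gamma_k=(1-|k|/M)^+$, and let $\sigma$ be the Fej\'er operator, $\sigma e_k=\gamma_ke_k$.

\begin{lemma}\label{place}
Let $\mathcal B$ be a finite set of tame forms, let $N\ge D\ge0$ and $M\ge1$ be integers, and let $\eps>0$. There is a positive operator $U\colon L^1(\T)\to\Pol$ such that $U1=1$, $Ue_k=0$ for $|k|\ge M$, and the spectrum of $Ue_k$ lies in $(N,\infty)$ for $k\ge1$. Moreover, for every $B\in\mathcal B$, with symbol $a$, and for $|s|,|t|\le D$:
\begin{align}
\Big|\int az^{s-t}\,Ue_k\,\overline{Ue_l}\,dm-\delta_{kl}\gamma_k^2\int az^{s-t}\,dm\Big|&\le\eps,\label{Ua}\\
\Big|B(z^sUe_k,z^tUe_l)-\delta_{kl}\gamma_k^2\int az^{s-t}\,dm\Big|&\le\eps.\label{Ub}
\end{align}
Here \eqref{Ua} holds for all $k$ and $l$. Inequality \eqref{Ub} holds when $k\ge1$, and also when $k=0$, $l\ne0$ and $s\ge1$.
\end{lemma}

\noindent{\bf Proof.} Only the indices $|k|,|l|<M$ matter. Let $q$ be a large integer. In this proof, the constants in $O(\cdot)$ depend only on $\mathcal B$, $D$ and $M$.

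Cut $\T$ into $q$ equal arcs, with centers $x_1,\dots,x_q$. Let $p_1,\dots,p_q$ be the Fej\'er means of their indicator functions, of a common degree $\nu$. Then $p_j\ge0$, $\sum_jp_j=1$ and $\int p_j\,dm=1/q$. For $\nu$ large,
\begin{equation}\label{pj}
\Big\|1-\sum_jp_j^2\Big\|_1\le\frac1q,\qquad\|(z-x_j)p_j\|_\infty\le\frac8q,\qquad\|(z-x_j)p_j\|_1\le\frac8{q^2}\,\cdot
\end{equation}
By the Riemann-Lebesgue lemma, there is a prime $N_0>\max(N,M)$ such that the symbols of all the forms of $\mathcal B$ satisfy
\begin{equation}\label{RL}
|\widehat a(n)|\,\Big(\sum_j\|\widehat{p_j}\|_{\ell_1}\Big)^2\le\frac1q\qquad\text{for }|n|\ge N_0-2D .
\end{equation}
Put $\pi_j(z)=p_j(z^{N_0})$. We shall choose integers $N_1,\dots,N_q$ with
\begin{equation}\label{lac}
N_j\ge(M+2\nu+1)\,N_{j-1},
\end{equation}
a set $G\subseteq\{1,\dots,q\}$ whose complement has $O(\sqrt q)$ elements, and points $u_j\in\T$. The operator will be
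\[
Uf(z)=\sum_{j\in G}\pi_j(z)\,(\sigma f)(u_jz^{N_j})+\sum_{j\notin G}\pi_j(z)\int f\,dm .
\]
It is positive and $U1=1$. For $k\ne0$,
\[
Ue_k=\gamma_k\sum_{j\in G}u_j^k\,h_{j,k},\qquad\text{where }h_{j,k}=\pi_j\,z^{kN_j}.
\]
The assertion on the spectrum follows from \eqref{lac}. Also by \eqref{lac}, the non-zero frequencies of $Ue_k\overline{Ue_l}$ have modulus at least $N_0$. When $(k,l)\ne(0,0)$, the mean of this polynomial is
\[
\delta_{kl}\gamma_k^2\sum_{j\in G}\int p_j^2\,dm=\delta_{kl}\gamma_k^2+O(q^{-1/2}).
\]
By \eqref{RL}, the left-hand side of \eqref{Ua} is therefore $O(q^{-1/2})$, whatever the remaining choices are. We now make them so as to get \eqref{Ub}.
\smallskip

1) \emph{Choice of the $N_j$.} Fix $B$, $s$, $t$ and $1\le k<M$. For large $n$, let
\[
\varphi_j(n)=B(z^{n+s}\pi_j,z^{n+t}\pi_j).
\]
By \eqref{tame}, $\varphi_j=O(1/q)$. The value of $B$ does not change when both arguments are multiplied by $x_j$. Hence \eqref{tame} and \eqref{pj} give $\varphi_j(n+N_0)-\varphi_j(n)=O(q^{-2})$. The integers $iN_0$, $0\le i<k$, form a complete system of residues modulo $k$. So, by \eqref{dilation},
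\[
\LIM_n\varphi_j(kn)=\LIM_n\varphi_j(n)+O(q^{-2})=\int az^{s-t}\pi_j^2\,dm+O(q^{-2}).
\]
We can thus find, one after the other, finitely supported laws for independent random integers $N_1,\dots,N_q$ with two properties. First, \eqref{lac} always holds. Second, for all $B,s,t,k$, the expectation of $\varphi_j(kN_j)$ is $\int az^{s-t}\pi_j^2\,dm+O(q^{-2})$.

The sum $\sum_j\varphi_j(kN_j)$ then has expectation $\int az^{s-t}\,dm+O(1/q)$ and variance $O(1/q)$. There are $O(1)$ such sums. Hence we can fix the $N_j$ so that, in every case,
\begin{equation}\label{diag}
\sum_{j=1}^qB(z^sh_{j,k},z^th_{j,k})=\int az^{s-t}\,dm+O(q^{-1/2}).
\end{equation}

2) \emph{Choice of $G$.} Consider the $O(1)$ sequences
\[
b_j=B(z^sh_{j,k},z^t)\quad(k\ge1),\qquad b_j=B(z^s,z^th_{j,l})\quad(s\ge1,\ l\ne0).
\]
We have $\|\sum_j\theta_jh_{j,k}\|_\infty\le1$ whenever $|\theta_j|\le1$. So each of these sequences satisfies $\sum_j|b_j|=O(1)$. Let $G$ be the set of those $j$ for which $|b_j|\le q^{-1/2}$ in all of them. Its complement has $O(\sqrt q)$ elements, and
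\begin{equation}\label{lin}
\sum_{j\in G}|b_j|^2=O(q^{-1/2}).
\end{equation}
The terms of \eqref{diag} are $O(1/q)$, so \eqref{diag} remains true when the sum is restricted to $G$.
\smallskip

3) \emph{Choice of the $u_j$.} For $k\ge1$ and $l\ne0$, let $b_{ij}=B(z^sh_{i,k},z^th_{j,l})$. By \eqref{tame}, $b_{ij}=O(1/q)$, and $\sum_{i,j}\theta_i\theta'_jb_{ij}=O(1)$ whenever $|\theta_i|,|\theta'_j|\le1$. Khintchine's inequality turns the second bound into $\sum_i(\sum_j|b_{ij}|^2)^{1/2}=O(1)$. By the first bound, each term of this sum is $O(q^{-1/2})$. Hence
\begin{equation}\label{bilin}
\sum_{i,j}|b_{ij}|^2=O(q^{-1/2}).
\end{equation}
Take the $u_j$ independent and uniform on $\T$. In the sum $\sum_{i,j\in G}u_i^k\bar u_j^{\,l}b_{ij}$, set apart the terms with $i=j$ if $k=l$; they are evaluated by \eqref{diag}. Among the other terms, each character of $\T^q$ occurs at most twice. By \eqref{bilin}, their sum has mean square $O(q^{-1/2})$. By \eqref{lin}, the same holds for the sums $\sum_{j\in G}u_j^kb_j$ and $\sum_{j\in G}\bar u_j^{\,l}b_j$, which correspond to $l=0$ and to $k=0$.

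For some choice of the $u_j$, all the left-hand sides of \eqref{Ub} are therefore $O(q^{-1/4})$. It remains to take $q$ large. \qed
\medskip

The next lemma does not involve $T$. Let $\theta,r\in(0,1)$ and let $L\ge1$ be an integer. Cut $\T$ into equal arcs $I_1,\dots,I_L$, with centers $\omega_1,\dots,\omega_L$. Put
\[
b(w)=\frac{w+r}{1+rw},\qquad\chi(w)=\Big(\frac{1+w}2\Big)^\theta .
\]
For $f\in C(\T)$, we define
\[
W_if(w)=f(\omega_ib(w))-(P_r*f)(\omega_i),\qquad V_if=\chi\,W_if,
\]
and, for $\zeta\in I_i$ and $w\in\T$,
\[
Vf(\zeta,w)=(P_r*f)(\zeta)+V_if(w),\qquad Wf(\zeta,w)=(P_r*f)(\zeta)+W_if(w).
\]
The image of $m$ under $b$ is $P_r\,m$. Hence $W_if$ has mean zero, and $\tri{V_i}$ and $\tri{W_i}$ are finite. Both $V_i$ and $W_i$ map $A$ into $A_0$ and vanish on constants. The adjoint of $W_i$ is given by
\begin{equation}\label{Wstar}
W_i^*h(x)=P_r(\bar\omega_ix)\Big[h\big(b^{-1}(\bar\omega_ix)\big)-\int h\,dm\Big],
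\end{equation}
so it preserves continuity.

\begin{lemma}\label{split}
Let $\mathcal F\subseteq A$ be finite and let $\eps>0$. One can choose $\theta$, $r$ and $L$ so that
\[
\tri V\le1+\eps,\qquad\tri W\le1+\eps,\qquad\tri{W^*V-I}\le\eps,
\]
and $\|V_if\|_\infty\le\eps$ for all $f\in\mathcal F$ and all $i$.
\end{lemma}

\noindent{\bf Proof.} Let $\eta=\eps/3$. We have $|\chi|\le1$ and $|\arg\chi|\le\theta\pi/2$, and $\chi\to1$ almost everywhere as $\theta\to0$. Fix $\theta$ such that
\[
|\chi|+|1-\chi|\le1+\eta\qquad\text{and}\qquad\|1-\chi\|_1\le\eta .
\]
As $r\to1$, the function $b$ tends to $1$ uniformly on compact subsets of $\T\setminus\{-1\}$. Since $\chi(-1)=0$, we can fix $r$ so that the last assertion holds, whatever $L$ is.

Now let $L\to\infty$. For $\zeta\in I_i$, put
\[
Sf(\zeta,w)=f(\omega_ib(w)),\qquad S_0f(\zeta,w)=(P_r*f)(\omega_i).
\]
The kernel $P_r$ is uniformly continuous, so, in the norm $\tri\cdot$,
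\[
W=S+o(1),\qquad V=\chi S+(1-\chi)S_0+o(1).
\]
The operators $S$ and $S_0$ are positive and preserve $1$. Moreover
\[
\int Sf\,dm=\int S_0f\,dm=\int f\varrho\,dm,\qquad\text{where }\varrho(x)=\frac1L\sum_iP_r(\bar\omega_ix),
\]
and $\varrho\to1$ uniformly. As $S_0f$ does not depend on $w$,
\begin{equation}\label{S0}
\|(1-\chi)S_0f\|_1\le\eta\,\|\varrho\|_\infty\|f\|_1 .
\end{equation}
It follows that $\tri W\le1+o(1)$ and $\tri V\le1+\eta+o(1)$.

Next,
\[
W^*V=S^*S-S^*(1-\chi)S+S^*(1-\chi)S_0+o(1).
\]
The operator $S$ is multiplicative. So the first two terms are the multiplications by $\varrho$ and by $-S^*(1-\chi)$. The function
\[
S^*(|1-\chi|)(x)=\frac1L\sum_iP_r(\bar\omega_ix)\,\big|1-\chi\big(b^{-1}(\bar\omega_ix)\big)\big|
\]
is a Riemann sum, which tends uniformly to $\|1-\chi\|_1\le\eta$. This bounds the second term, and also the norm of the third term on $L^\infty$. The norm of the third term on $L^1$ is bounded by \eqref{S0}. Thus $\tri{W^*V-I}\le2\eta+o(1)$. \qed
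\medskip

We now describe the objects on which the induction runs. Let $\E$ denote integration in the second variable $w$ of $\T^2$.

\begin{definition}
A \emph{stage} of degree $D$ is a pair of operators $J,K\colon C(\T)\to C(\T^2)$, with $\tri J$ and $\tri K$ finite, of the form
\[
Jf(z,w)=\sum_{|s|\le D}z^s\,(J^{(s)}f)(w),\qquad Kg(z,w)=\sum_{|t|\le D}z^t\,(K^{(t)}g)(w),
\]
and such that:

{\rm (i)} for $f\in A_0$, the functions $J^{(s)}f$ and $K^{(s)}f$ belong to $A$, and they have mean zero if $s\le0$;

{\rm (ii)} $K1=1$ and $K\bar g=\overline{Kg}$;

{\rm (iii)} the adjoint of each $K^{(t)}$ maps $C(\T)$ into itself.
\end{definition}

Given a stage, we write $f_s$ and $g_t$ for the functions $J^{(s)}f$ and $K^{(t)}g$ minus their means. The forms
\[
\alpha_{s,t}(f,g)=\int J^{(s)}f\,dm\ \overline{\int K^{(t)}g\,dm},\qquad\beta_{s,t}(f,g)=\langle f_s,g_t\rangle
\]
have finite norm $\tri\cdot$. To a tame form $B$ with symbol $a$ we attach the following form on $A_0\times C(\T)$:
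\begin{equation}\label{Theta}
\Theta_B(f,g)=B(\E Jf,\E Kg)+\int_{\T^2}a(z)\,(Jf-\E Jf)\,\overline{(Kg-\E Kg)}\,dm .
\end{equation}
Equivalently,
\begin{equation}\label{Theta2}
\Theta_B=\sum_{s\ge1,\ t}B(z^s,z^t)\,\alpha_{s,t}+\sum_{s,t}\Big(\int az^{s-t}\,dm\Big)\beta_{s,t}.
\end{equation}

\begin{lemma}\label{refine}
Let $(J,K)$ be a stage with $\tri J,\tri K<\lambda$. Let $\mathcal B$ be a finite set of tame forms, let $n\ge1$ and let $\eps>0$. There is a stage $(J',K')$, with $\tri{J'},\tri{K'}<\lambda$, such that:

{\rm (a)} $\|\E J'f-\E Jf\|_\infty\le\|Jf-\E Jf\|_\infty$ for every $f\in A_0$;

{\rm (b)} $\|J'f-\E J'f\|_\infty\le\eps$ for $f=e_1,\dots,e_n$;

{\rm (c)} $\E K'g-\E Kg$ has no frequency in $[-n,n]$, for every $g\in C(\T)$;

{\rm (d)} the forms attached to the two stages satisfy $\tri{\Theta'_B-\Theta_B}<\eps$ for every $B\in\mathcal B$.
\end{lemma}

\noindent{\bf Proof.} Let $D$ be the degree of the stage. The parameters are chosen in the following order.

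First take a small $\eps_1>0$. Apply Lemma~\ref{split}, with $\eps_1$, to the functions $f_s$, where $f\in\{e_1,\dots,e_n\}$ and $|s|\le D$. Choose a trigonometric polynomial $\kappa_0$ with $\widehat{\kappa_0}=1$ on $[-D,D]$ and $\|\kappa_0\|_1<1+\eps_1$. Choose then a trigonometric polynomial $\kappa\ge|\kappa_0|$ with $\int\kappa\,dm\le1+\eps_1$.

Next take a large $M$. Last, take a small $\eps_2>0$, and let $U$ be given by Lemma~\ref{place}, with $\eps_2$ and $N=n+D+\deg\kappa$.

We define
\[
J'f(z,w)=\sum_{|s|\le D}z^s\Big[U\big(P_r*J^{(s)}f\big)(z)+\sum_iU\ind_{I_i}(z)\,\big(V_iJ^{(s)}f\big)(w)\Big],
\]
and we define $K'$ in the same way from $K$ and the $W_i$.
\smallskip

1) \emph{The norms.} Let $H(z,\zeta,w)=V[Jf(z,\cdot)](\zeta,w)$. Then
\begin{equation}\label{H}
J'f(z,w)=U[H(z,\cdot,w)](z).
\end{equation}
This gives $\|J'f\|_\infty\le\|H\|_\infty\le(1+\eps_1)\|Jf\|_\infty$. The function $H$ has degree at most $D$ in $z$. So $|H|\le\kappa*|H|$, the convolution being taken in $z$. The operator $U$ is positive, and $\int z^sUh\,dm=\delta_{s0}\int h\,dm$ for $|s|\le N$ and $h\in L^1$. Therefore
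\[
\|J'f\|_1\le\int_{\T^3}\kappa*|H|\,dm\le(1+\eps_1)^2\|Jf\|_1 .
\]
The same estimates hold for $K'$. For small $\eps_1$, both norms are less than $\lambda$.
\smallskip

2) \emph{The new pair is a stage, and {\rm (a)}, {\rm (b)}, {\rm (c)} hold.} For $f\in A_0$ we have $f_s\in A_0$, and
\begin{equation}\label{parts}
\E J'f=\E Jf+\sum_sz^s\,U(P_r*f_s),\qquad J'f-\E J'f=\sum_{s,i}z^s\,U\ind_{I_i}(z)\,V_if_s(w).
\end{equation}
The same formulas hold for $K'g$, with $W_i$ in place of $V_i$, for every $g\in C(\T)$. As $N\ge n+D$, they give (i) and (c). They also give (b) for small $\eps_1$, since the functions $U\ind_{I_i}$ are non-negative with sum $1$.

At a point $z$, the difference $\E J'f-\E Jf$ equals $U(P_r*h)(z)$, where $h=Jf(z,\cdot)-\E Jf(z)$. This proves (a). Property (ii) follows from the analogue of \eqref{H} for $K'$. Each coefficient of $K'$ is a linear combination of the operators $W_iK^{(t)}$ and $g\mapsto\langle K^{(t)}g,e_l\rangle1$. So (iii) follows from \eqref{Wstar}.
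\smallskip

3) \emph{Proof of {\rm (d)}.} Insert \eqref{parts} in \eqref{Theta}. Expand $P_r*f_s$, $P_r*g_t$ and $\ind_{I_i}$ in Fourier series; only the frequencies of modulus less than $M$ contribute. Recall that $f_s\in A_0$, that $g_t$ has mean zero, and that $\E Jf\in\Pol_+$. Thus \eqref{Ub} applies to every term containing $B$, except $B(\E Jf,\E Kg)$. Inequality \eqref{Ua} applies to every term containing $a$. We obtain
\begin{equation}\label{expand}
\Theta'_B(f,g)=B(\E Jf,\E Kg)+\sum_{s,t}\Big(\int az^{s-t}\,dm\Big)\Gamma_M(f_s,g_t)+\Delta(f,g),
\end{equation}
where
\[
\Gamma_M(u,v)=\langle\sigma(P_r*u),\sigma(P_r*v)\rangle+\sum_{i,j}\langle\sigma\ind_{I_i},\sigma\ind_{I_j}\rangle\,\langle V_iu,W_jv\rangle .
\]
The error $\Delta$ is a linear combination, with coefficients of modulus at most $\eps_2$, of a finite list of forms which does not depend on $U$. Each of these forms is either $\langle V_if_s,W_jg_t\rangle$, or a Fourier coefficient of $Jf$ times the conjugate of a Fourier coefficient of $Kg$. They all have finite norm $\tri\cdot$. Hence, $M$ being fixed, $\tri\Delta\to0$ as $\eps_2\to0$.

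When $M\to\infty$, the form $\Gamma_M$ tends, in the norm $\tri\cdot$, to
\[
\langle P_r*u,P_r*v\rangle+\frac1L\sum_i\langle V_iu,W_iv\rangle .
\]
For $u\in A_0$ this equals $\langle Vu,Wv\rangle$, because $V_iu$ and $W_iv$ have mean zero. By Lemma~\ref{split}, the limit is within $\eps_1$ of the form $\langle u,v\rangle$.

Compare now \eqref{expand} with \eqref{Theta2}. For $M$ large, and then $\eps_2$ small, we get $\tri{\Theta'_B-\Theta_B}\le C\eps_1$, where $C$ depends only on $(J,K)$ and $\mathcal B$. This gives (d). \qed
\bigskip

\noindent{\bf Proof of Theorem~\ref{main}.} Let $B(f,g)=\langle Tf,g\rangle$, and let $a$ be its symbol. Then $\int a\,dm=c$. We start from the stage of degree $0$
\[
J_0f(z,w)=K_0f(z,w)=f(w),
\]
whose attached form is $\Theta_0(f,g)=c\,\langle f,g\rangle$. Apply Lemma~\ref{refine} repeatedly, with $\lambda=1+\eps$. At the $n$-th step, use the parameters $n$ and $2^{-n}\eps$. We get stages $(J_n,K_n)$ and forms $\Theta_n$. By (d), there is an operator $R$ with $\tri R\le\eps$ such that
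\begin{equation}\label{limit}
\lim_n\Theta_n(f,g)=\langle cf+Rf,g\rangle\qquad(f\in\Pol_+,\ g\in\Pol).
\end{equation}

The operators $\E J_n$ and $\E K_n$ are uniformly bounded on $L^2(\T)$. Let $J$ and $K$ be cluster points of these two sequences in the weak operator topology. Then $\tri J,\tri K\le1+\eps$.

By (a) and (b), for $f\in\Pol_+$,
\begin{equation}\label{unif}
\|J_nf-\E J_nf\|_\infty\to0\qquad\text{and}\qquad\sum_n\|\E J_{n+1}f-\E J_nf\|_\infty<\infty .
\end{equation}
So $Jf$ is the uniform limit of the polynomials $\E J_nf\in\Pol_+$, and $Jf\in A_0$.

By (c), each Fourier coefficient of $\E K_ng$ is constant from some rank on, and this rank does not depend on $g$. Hence $\E K_ng\to Kg$ weak-star in $L^\infty$, for $g\in\Pol$. Put $Q=K^*$. For $k\ge1$ and $n$ large, $Qe_k=(K_n^{(k)})^*1$, which is continuous by (iii). By (i) and (ii), $Ke_l$ has no positive frequency when $l\le0$. Thus $Qe_k\in A_0$.

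By \eqref{interp}, $J$ and $Q$ therefore act on $X_0$, with norm at most $1+\eps$. Let $f\in\Pol_+$ and $g\in\Pol$. In formula \eqref{Theta} for $\Theta_n$, the integral tends to $0$ by \eqref{unif}. The first term tends to $\langle TJf,Kg\rangle$, since $T\E J_nf\to TJf$ in $L^1$. By \eqref{limit},
\[
QTJf-cf=Rf\qquad(f\in\Pol_+).
\]
By \eqref{interp} again, $\|QTJ-cI\|\le\eps$ on $X_0$. \qed

\section{Other spaces}\label{other}

\subsection{Polydisk algebras}

\begin{theorem}\label{poly}
Let $d\ge1$. For every bounded operator $T$ on $A(\D^d)$, the identity factors through $T$ or through $I-T$.
\end{theorem}

We work on the isometric space $A_0^d=z_1\cdots z_d\,A(\D^d)$. With the next subsection in mind, we allow any bounded operator $T\colon A_0^d\to H^\infty(\D^d)$.

For $S\subseteq\{1,\dots,d\}$, let $B_S(f,g)$ be obtained from
\[
\Big\langle T\Big(f\prod_{i\in S}z_i^{n_i}\Big),\ g\prod_{i\in S}z_i^{n_i}\Big\rangle
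\]
by applying $\LIM$ successively in each $n_i$, $i\in S$. Here $f$ and $g$ are trigonometric polynomials, and the exponents of $f$ are positive in the variables outside $S$. Clearly
\begin{equation}\label{BS}
|B_S(f,g)|\le\|T\|\,\|f\|_\infty\|g\|_1 .
\end{equation}

\begin{lemma}\label{commute}
The form $B_S$ does not depend on the order in which the means are taken.
\end{lemma}

\noindent{\bf Proof.} Fix $v\in\Z^d$. For a polynomial $f\in A_0^d$ and $x\in\T^d$, put $f^x(z)=f(\bar x_1z_1,\dots,\bar x_dz_d)$. Then
\[
\sum_s\widehat f(s)\,\langle Tz^s,z^{s+v}\rangle=\lim_{\rho\to1^-}\int_{\T^d}\bar x^{\,v}\,(Tf^x)(\rho x)\,dm(x),
\]
and this has modulus at most $\|T\|\,\|f\|_\infty$. By the Hahn-Banach theorem, there is a measure $\mu_v$ on $\T^d$ such that $\langle Tz^s,z^{s+v}\rangle=\int z^s\,d\mu_v$ whenever all the $s_i$ are positive.

The logarithmic averages of $z_i^n$ converge boundedly, at every point, to the indicator function of $\{z_i=1\}$. Hence, for every order of the means, $B_S(z^s,z^{s+v})$ is the integral of $z^s\,d\mu_v$ over the set where $z_i=1$ for all $i\in S$. \qed
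\medskip

\noindent{\bf Proof of Theorem~\ref{poly}.} Let $c=B_{\{1,\dots,d\}}(1,1)$ and let $\eps>0$. Suppose that a stage is given for each variable $i$, with forms $\alpha^i_{s,t}$ and $\beta^i_{s,t}$. We put
\[
\Theta=\sum_S\ \sum_{s,t\in\Z^d}B_S(z^s,z^t)\ \bigotimes_{i\notin S}\alp^i_{s_i,t_i}\otimes\bigotimes_{i\in S}\beta^i_{s_i,t_i},
\]
where $s_i\ge1$ for $i\notin S$. This sum is finite. If all the stages are $(J_0,K_0)$, then $\Theta(f,g)=c\,\langle f,g\rangle$ for every polynomial $f\in A_0^d$.

Fix $i$, a set $S$ which does not contain $i$, and the indices $s_j,t_j$ for $j\ne i$. The numbers $B_S(z^s,z^t)$, indexed by $(s_i,t_i)$, are the matrix of a form $B'$ in one variable. This form is tame by \eqref{BS}. By Lemma~\ref{commute}, its symbol $a'$ satisfies
\[
\int a'z^{s_i-t_i}\,dm=B_{S\cup\{i\}}(z^s,z^t).
\]
Group the terms of $\Theta$ which correspond to $S$ and to $S\cup\{i\}$, and use \eqref{Theta2}. We find that $\Theta$ is a finite sum of tensor products. In each of them, the $i$-th factor is $\Theta_{B'}$ for some tame form $B'$. The other factors do not depend on the $i$-th stage and have finite norm $\tri\cdot$. By Lemma~\ref{refine}, we can therefore replace the $i$-th stage so that $\Theta(f,g)$ changes by $\langle R'f,g\rangle$, with $\tri{R'}$ as small as we wish.

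Do this for $i=1,\dots,d$ in turn, and repeat indefinitely, with $\lambda=1+\eps$. In the $n$-th round, use the parameter $n$, a tolerance at most $2^{-n}$ in Lemma~\ref{refine}, and require $\tri{R'}\le2^{-n}\eps/d$. In each variable we get limit operators, as in the proof of Theorem~\ref{main}. Let $J$ and $K$ be their tensor products. Then $\tri J$ and $\tri K$ are at most $(1+\eps)^d$, and $J$ and $K^*$ map $A_0^d$ into itself.

Let $f=f^1\otimes\dots\otimes f^d\in A_0^d$ and $g=g^1\otimes\dots\otimes g^d$ be monomials, and let $J_n^i$ be the first operator of the $i$-th stage after $n$ rounds. The part of $\Theta(f,g)$ indexed by $S$ is the average over $w\in\T^d$ of $B_S(F_w,G_w)$, where
\[
F_w(z)=\prod_{i\notin S}\E J_n^if^i(z_i)\ \prod_{i\in S}\big(J_n^if^i-\E J_n^if^i\big)(z_i,w_i),
\]
and $G_w$ is defined in the same way from $g$. If $S\ne\emptyset$, this part tends to $0$, by \eqref{unif} and \eqref{BS}. If $S=\emptyset$, it tends to $\langle TJf,Kg\rangle$. By linearity, for all polynomials $f\in A_0^d$ and all trigonometric polynomials $g$,
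\begin{equation}\label{polyest}
|\langle TJf,Kg\rangle-c\,\langle f,g\rangle|\le\eps\,\|f\|_\infty\|g\|_1 .
\end{equation}

If $T$ maps $A_0^d$ into itself, this means that $\|K^*TJ-cI\|\le\eps$. The constant attached to $I-T$ is $1-c$, and we conclude as before. \qed

\subsection{Preduals}

Let $Y_d$ be the quotient of $L^1(\T^d)$ by the annihilator of $H^\infty(\D^d)$. Its dual is $H^\infty(\D^d)$, and $Y_1=L^1/H^1_0$.

\begin{theorem}\label{predual}
For every bounded operator $S$ on $Y_d$, the identity factors through $S$ or through $I-S$.
\end{theorem}

\noindent{\bf Proof.} Up to an isometry, $Y_d=L^1(\T^d)/\mathcal N$, where $\mathcal N$ is the closed span of the monomials having at least one exponent $\le0$. For the pairing $\langle\cdot,\cdot\rangle$, its dual is $z_1\cdots z_d\,H^\infty(\D^d)$. By Fej\'er summation, the polynomials of the unit ball of $A_0^d$ form a norming set.

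Let $T$ be the restriction to $A_0^d$ of the adjoint of $S$, and take $J$, $K$ and $c$ as in \eqref{polyest}. The operators $J$ and $K^*$ preserve $A_0^d$. So $J^*$ and $K$, which are bounded on $L^1$, preserve $\mathcal N$ and act on $Y_d$. Inequality \eqref{polyest} gives $\|J^*SK-\bar cI\|\le\eps$ on $Y_d$. Again, $I-S$ corresponds to the constant $1-c$. \qed

\section{Primary spaces}\label{prim}

\begin{theorem}\label{primary}
The disk algebra and $L^1/H^1_0$ are primary. More generally, $A(\D^d)$ and $Y_d$ are primary for every $d\ge1$.
\end{theorem}

We need one more fact. For the disk algebra it is due to Wojtaszczyk \cite{Woj}; we include a short proof which covers all our cases.

\begin{lemma}\label{sums}
The $c_0$-sum of a sequence of copies of $A(\D^d)$ is isomorphic to a complemented subspace of $A(\D^d)$. The $\ell_1$-sum of a sequence of copies of $Y_d$ is isomorphic to a complemented subspace of $Y_d$.
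\end{lemma}

\noindent{\bf Proof.} All the operations below act on the first variable, denoted by $z$. Let $Z$ be the $c_0$-sum, and let $v(z)=(1-z^2)/2$. Since $v(z)+v(iz)=1$, the polynomial $p=(3-2v)v^2$ satisfies $p(z)+p(iz)=1$. Thus $f$ is recovered from the two functions $g_1(z)=v(z)^2f(z)$ and $g_2(z)=v(z)^2f(-iz)$ by the formula
\[
f(z)=[(3-2v)g_1](z)+[(3-2v)g_2](iz).
\]
Using two coordinates of $Z$ for each given one, we see that the identity of $Z$ factors through the operator $M_{v^2}$ of coordinatewise multiplication by $v^2$. Hence it factors through every operator close enough to $M_{v^2}$.

Let $0<\eta<1$. Put $\varphi_k(z)=(z-\rho_k)/(1-\rho_kz)$, with $0<\rho_k<1$, and $v_k=v\circ\varphi_k$. Each $v_k$ vanishes at $1$. As $\rho_k\to1$, it tends to $0$ uniformly on compact subsets of $\overline\D\setminus\{1\}$. We can therefore choose $\rho_k\to1$ so that the sets $\{|v_k|>\eta2^{-k}\}$, $k\ge1$, are pairwise disjoint. Then
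\[
\sum_k|v_k|\le2\qquad\text{and}\qquad|v_k|\sum_{l\ne k}|v_l|\le2\eta .
\]
Define
\[
\Xi\big((f_k)_k\big)=\sum_k(vf_k)\circ\varphi_k,\qquad\Pi g=\big(v\cdot(g\circ\varphi_k^{-1})\big)_k .
\]
The above inequalities give $\|\Xi\|\le2$ and $\|\Pi\Xi-M_{v^2}\|\le2\eta$.

The operator $\Xi$ maps $Z$ into the subspace of those functions of $A(\D^d)$ which vanish for $z=1$. This subspace is complemented. The operator $\Pi$ maps it into $Z$, because $\varphi_k^{-1}\to1$ uniformly away from $-1$, and $v(-1)=0$. For small $\eta$, the identity of $Z$ thus factors through $A(\D^d)$. This is the first assertion.

The same formulas factor the identity of the $\ell_\infty$-sum of copies of $H^\infty(\D^d)$ through $H^\infty(\D^d)$. All the maps respect bounded pointwise convergence in $\D^d$, so they are weak-star continuous. The second assertion follows by passing to the preduals. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{primary}.} Let $X$ be $A(\D^d)$ or $Y_d$, and let $Z$ be the corresponding sum in Lemma~\ref{sums}. The space $Z$ is isomorphic to the $c_0$-sum, or to the $\ell_1$-sum, of a sequence of copies of itself. So Pe\l czy\'nski's decomposition method applies (see \cite{LT}, vol.~I, proof of Theorem~2.a.3): if each of $E$ and $Z$ is isomorphic to a complemented subspace of the other, then $E$ is isomorphic to $Z$. By Lemma~\ref{sums}, $X$ is therefore isomorphic to $Z$.

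Let $X=E\oplus F$, and let $P$ be the projection onto $E$ along $F$. By Theorem~\ref{poly} or Theorem~\ref{predual}, we may assume, after exchanging $E$ and $F$ if necessary, that $I=QPJ$. Then $PJ$ embeds $X$ into $E$, and $PJQ$ projects $E$ onto the image. Hence $E$ is isomorphic to $Z$, and so to $X$. \qed
\medskip

The factorization theorems also determine the largest ideal of operators on these spaces. The set below was introduced by Dosev and Johnson \cite{DJ}.

\begin{corollary}
Let $X$ be one of the spaces $HM^\Psi$, $A(\D^d)$ or $Y_d$. The operators through which the identity of $X$ does not factor form the unique maximal two-sided ideal of the algebra of bounded operators on $X$.
\end{corollary}

\noindent{\bf Proof.} This set is stable under composition on either side, it does not contain $I$, and it contains every proper two-sided ideal. It remains to see that it is stable under addition. If $I=Q(S+T)J$, then the identity factors through $QSJ$ or through $I-QSJ=QTJ$. So it factors through $S$ or through $T$. \qed
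\medskip

\noindent{\bf Remarks.} 1) For every Orlicz function $\Psi$ and every decomposition $HM^\Psi=E\oplus F$, Theorem~\ref{main} shows that one of the summands contains a complemented copy of $HM^\Psi$. We do not know whether $HM^\Psi$ is always primary, because we have no substitute for Lemma~\ref{sums} when $\Psi$ is arbitrary.

2) The proof of Theorem~\ref{poly} relies on the product structure of $\T^d$. It does not decide whether the algebra of the unit ball of $\mathbb C^d$ is primary for $d\ge2$.

\end{document}
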